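\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}\newcommand{\ld}{{}^L}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fZ}{\mathfrak{Z}}\newcommand{\fa}{\mathfrak{a}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hg}{\wh{\mathfrak{g}}}\newcommand{\hp}{\wh{\mathfrak{p}}}\newcommand{\hht}{\wh{\mathfrak{t}}}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Par}{Par}\DeclareMathOperator{\Div}{Div}
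\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\IndCoh}{IndCoh}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\at}{at}\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{The categorical local Langlands conjecture in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the categorical local Langlands conjecture of Fargues and Scholze, with $\ol\Q_\ell$-coefficients, for every quasi-split $p$-adic group when $p$ is large. The main tool is a formula for Atiyah classes on the stack of L-parameters in terms of Chern classes on Hecke stacks. Integrally, it shows that multiplicities are constant along congruences, and this turns the inertial computation of Cotner and Feng into the conjecture at irreducible parameters. Rationally, it lets us treat reducible parameters without computing Whittaker coefficients of Eisenstein series.
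\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ with ramification index $e_F$, let $G$ be a quasi-split connected reductive $F$-group, and let $k=\ol\Q_\ell$ with $\ell\neq p$. Fargues and Scholze \cite{FS} attach a semisimple L-parameter to each irreducible representation of $G(F)$, and they conjecture that this map comes from an equivalence of categories. Cotner and Feng \cite{CF} recently computed these parameters on inertia when $p$ is large. Starting from their result, we prove the conjecture when $p$ is large.

\subsection{The main theorems}

Fix a Whittaker datum, and let $\cW\in D(\Bun_G,k)$ be the extension by zero of the Gelfand--Graev representation. Perfect complexes on the stack $\Par_G$ of L-parameters act on $D(\Bun_G,k)$. Let
\[
c\colon D(\Bun_G,k)\longrightarrow\QCoh(\Par_G)
\]
be the right adjoint of $\cF\mapsto\cF*\cW$.

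\begin{thm}\label{thm:main}
There is a constant $C$, depending only on the absolute root datum of $G$, with the following property. If $p\geq Ce_F$, then $c$ is an equivalence from the compact objects of $D(\Bun_G,k)$ onto the bounded coherent complexes on $\Par_G$ with quasi-compact support. It extends to a $\Perf(\Par_G)$-linear equivalence
\[
D(\Bun_G,k)\simeq\IndCoh(\Par_G)
\]
which sends $\cW$ to the structure sheaf.
\end{thm}

This is \cite[Conjecture X.1.4]{FS} for these groups. There is no restriction on the type of $G$ or on the depth.

\begin{cor}\label{cor:main}
Suppose that $p\geq Ce_F$.
\begin{enumerate}
\item The Fargues--Scholze correspondence is a bijection from the generic irreducible representations of $G(F)$ to the semisimple L-parameters.
\item If $\varphi$ is irreducible with centralizer $S$, then the pairs $(b,\pi)$ with $b\in B(G)$ and $\pi$ an irreducible representation of $G_b(F)$ with parameter $\varphi$ are in bijection with the irreducible representations of $S$.
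\item A sheaf on $\Bun_G$ is killed by all proper constant terms if and only if it is supported on irreducible parameters.
\item For every $b\in B(G)$, the derived category of smooth representations of $G_b(F)$ embeds fully faithfully in $\IndCoh(\Par_G)$.
\end{enumerate}
\end{cor}

\begin{remark}
We do not treat small $p$, integral coefficients, or local function fields. We also do not compare the Fargues--Scholze and Kaletha parameters on Frobenius. The hypothesis on $p$ comes from three results that we quote: those of \cite{CF}, the character identities of \cite{FKS}, and a count deduced from \cite{Mis}. The count enters only in \S\ref{ss:count}.
\end{remark}

\subsection{Related work}

Zou \cite{Zou} proved the conjecture for tori. The closest earlier work is that of Hansen and Mann \cite{HM}. They prove the conjecture for $\mathrm{GL}_n$ assuming that $c$ commutes with Eisenstein series. Under the same assumption they give an inductive criterion for groups whose classical correspondence is well understood and agrees with that of Fargues and Scholze; see also \cite{HSX} and \cite{Cas}. We use neither hypothesis. Zhu \cite{Zhu} proved a tame categorical correspondence for unramified groups, using sheaves on the stack of isocrystals. That category is compared with $D(\Bun_G)$ in \cite{GHILZ}. Corollary \ref{cor:main}(1) strengthens the surjectivity on inertia proved in \cite{CF}, and (3) was conjectured in \cite{HHS}.

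\subsection{Derived Hecke operators}

For sheaves $A,B$ on $\Bun_G$, let $\cH(A,B)\in\QCoh(\Par_G)$ be their internal Hom for the spectral action, so that $c=\cH(\cW,-)$. Let $\cT$ be the tangent complex of $\Par_G$ shifted by $[-1]$. The next theorem holds for every $p$.

\begin{thm}[Theorem \ref{thm:leibniz} and Proposition \ref{prop:whittaker}]\label{thm:intro-leibniz}
There are natural maps $\alpha_A\colon\cT*A\to A$ such that the Atiyah class of $\cH(A,B)$ is $\alpha_B-\alpha_A$. Moreover, $\alpha_\cW=0$.
\end{thm}

Several earlier ideas lie behind this. In geometric Langlands, Beraldo \cite{Ber} proposed that Hochschild cochains of the stack of local systems act by derived Hecke operators, and a flat connection on the analogue of $\cH(\cW,\cW)$ is used in \cite{GLC}. Over function fields, commutator relations supported on the diagonal appear in work of Liu and Wang \cite{Liu,Wan}. The use of such classes to control Galois deformations goes back to Flach \cite{Fla}.

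\subsection{Discussion of the proofs}

Put $\cA=\cH(\cW,\cW)$. At an irreducible parameter we must show that $\cA$ has rank one. An integral form of Theorem \ref{thm:intro-leibniz} shows that $\cA$ is perfect near suitable parameters modulo $\ell$, so its rank is the same at congruent parameters. As in \cite{CF}, we combine congruences at several primes with unramified base change of large prime degree. This reduces us to very regular parameters, where the packets are understood.

At a reducible parameter $\varphi$, Theorem \ref{thm:intro-leibniz} computes the action of the Lie algebra of the centralizer of $\varphi$ on the fiber of $\cH(A,B)$. This bounds the weights of the fiber. Together with support estimates for Eisenstein series, the bound shows that $c$ is fully faithful and has coherent values. A Drinfeld--Pl\"ucker argument gives essential surjectivity. What remains is a direct factor made of supercuspidal blocks, and a count of elliptic representations shows that it is zero.

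\subsection{Outline of the paper}

We fix notation in \S\ref{s:notation} and prove Theorem \ref{thm:intro-leibniz} in \S\ref{s:derived}. Irreducible parameters are treated in \S\ref{s:irreducible}. In \S\ref{s:eis} we collect what we need about Eisenstein series, and in \S\ref{s:ff} we prove full faithfulness near a reducible parameter. The proof is completed in \S\ref{s:final}.

\section{Notation and conventions}\label{s:notation}

\subsection{Groups}

We write $q$ for the cardinality of the residue field, and $P_F\subset I_F\subset W_F$ for the wild inertia, inertia and Weil groups. Fix a Borel subgroup $TU_0$ of $G$ and a generic character $\psi$ of $U_0(F)$. An L-parameter is \emph{irreducible} if it normalizes no proper parabolic subgroup of $\wh G$. A prime is \emph{small} if it is at most $\rk G+1$. Only small primes divide the order of a finite group of automorphisms of $X_*(T)$.

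Outside \S\ref{s:derived} we assume $p\geq Ce_F$. We take $C$ so large that $p$ is not small and the quoted results apply to all Levi subgroups of $G$, to their derived groups, and to the auxiliary groups $\widetilde G$ of \S\ref{ss:regular}. Only finitely many root data occur. In particular $G$ is tamely ramified, and the following theorem applies.

\begin{thm}[{\cite[Theorems 1.1.1 and 10.2.1]{CF}}]\label{thm:CF}
For every inner form of $G$, the Fargues--Scholze correspondence preserves depth and has finite fibers. An irreducible representation has irreducible parameter if and only if it is a non-singular supercuspidal. In that case its Fargues--Scholze and Kaletha parameters are conjugate on $I_F$.
\end{thm}

\subsection{The spectral action}\label{ss:action}

The coefficient ring $\Lambda$ is $k$ unless we say otherwise. We also allow a discrete valuation ring finite over $\Z_\ell^{\mathrm{unr}}$, provided that $\ell\nmid|\pi_0Z(G)|$. Put
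\[
\cC=\cC_G=D(\Bun_G,\Lambda),\qquad X=X_G=\Par_G=Z^1/\wh G,\qquad \fZ=\fZ_G=\cO(X).
\]
Sheaves on other v-stacks are taken in the six-functor formalism used in \cite{HHS}, which is obtained from \cite{Sch}. The symbol $\Hom$ denotes the mapping complex. We always work over finitely many connected components of $X$. There $W_F$ may be replaced by a discrete subquotient $W$. We use the following facts.
\begin{enumerate}
\item $\Perf(X)$ acts on $\cC$ and preserves compact objects. A representation $V$ of $(\ld G)^I$ gives a vector bundle with an action of $W^I$, and this bundle acts as the Hecke operator $T_V$ \cite[Chapters IX and X]{FS}.
\item $\Perf(X)$ is the colimit of the categories $\Perf(B\wh G^I)$ over finite sets $I$ with a map to $BW$ \cite[Chapter X]{FS}. The colimit is sifted, so it is also a colimit of categories without monoidal structure. Hence natural transformations of exact functors on $\Perf(X)$, and homotopies between them, may be given on the bundles $V$, equivariantly for $W^I$ and naturally in $(I,V)$.
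\item For compact $A$ and $B$, the complex $\Hom(A,B)$ is bounded with finitely generated cohomology over $\fZ$ \cite{DHKM1}. The Gelfand--Graev representation is projective, and its summands of bounded depth are finitely generated \cite{BH,DHKM2}. So $\cW$ is compact over each component of $X$, by Theorem \ref{thm:CF}.
\end{enumerate}
The object $\cH(A,B)$ is defined by $\Hom(\cF,\cH(A,B))=\Hom(\cF*A,B)$ for perfect $\cF$. We have $\cT=R\Gamma(W_F,\hg)$, and we write $\at_\cF\colon\cT\otimes\cF\to\cF$ for the Atiyah class.

\subsection{Completion at a parameter}\label{ss:completion}

Let $\varphi$ be a semisimple parameter over $k$. Let $H$ be its centralizer, $\fh$ the Lie algebra of $H$, and $\fv$ the space of monodromy operators compatible with $\varphi$. Let $\wh\fZ$ be the completion of $\fZ$ at $\varphi$, and let $\wh X$ and $\wh\cC$ be the base changes to $\wh\fZ$. By Luna's slice theorem, $\wh X$ is the base change of
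\[
\{(Y,N)\in\fh\oplus\fv:[Y,N]=0\}/H
\]
to the completion of its ring of invariants at the origin. The point $(Y,N)$ has Frobenius $\varphi(\mathrm{Fr})\exp Y$ and monodromy $N$. Let $x\colon BH\to\wh X$ be the closed point, and let $K$ be the Koszul complex on the coordinates of $\fh\oplus\fv$. A representation $\rho$ of $H$ gives a vector bundle on $\wh X$, also denoted $\rho$. It is a summand of a bundle $V$.

A complex on $\wh X$ is \emph{complete} if it is derived complete along $x$. This property is stable under limits and can be checked on cohomology sheaves. A complete complex $\cF$ with $K\otimes\cF=0$ vanishes. Coherent sheaves are complete, and $\wh X$ satisfies Grothendieck existence along $x$ \cite{AHR}. Hence a complete complex with finite-dimensional derived fiber at $x$ is perfect.

\begin{lemma}\label{lem:free}
Over $k$, a perfect complex with zero Atiyah class has locally free cohomology near every smooth point.
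\end{lemma}

\begin{proof}
Take a minimal free resolution, with differential $d$, over the power series ring at the point. The Atiyah class is given by the partial derivatives of $d$, so each of these has the form $[d,s]$. If the entries of $d$ lie in $\fm^n$, then so do their derivatives, and so the entries lie in $\fm^{n+1}$. Thus $d=0$.
\end{proof}

\section{Derived Hecke operators}\label{s:derived}

We write $\cS_V$ for the Satake sheaf of $V$ on the local Hecke stack, and $\mathbf 1$ for the unit. Perversity is relative to the legs.

\subsection{Construction}\label{ss:construction}

Let $\lambda$ be a dominant cocharacter, and let $j$ be the inclusion of its Schubert cell, of dimension $d$. Define representations $\Delta$ and $\nabla$ by $\cS_\Delta={}^pj_!\Lambda[d]$ and $\cS_\nabla={}^pj_*\Lambda[d]$. A modification of type $\lambda$ determines a parabolic reduction of the fiber of its source bundle. So a character $\omega$ of the centralizer of $\lambda$ defines a line bundle on the cell.

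\begin{lemma}\label{lem:chern}
The first Chern class of this line bundle extends to a map $\cS_\Delta\to\cS_\nabla(1)[2]$.
\end{lemma}

\begin{proof}
The class is a map $\cS_\Delta\to Rj_*\Lambda(1)[d+2]$. The cone $Q$ of $\cS_\nabla\to Rj_*\Lambda[d]$ is supported on the boundary and lies in perverse degrees $\geq1$. The $*$-restriction of $\cS_\Delta$ to the boundary lies in degrees $\leq-2$. So every map $\cS_\Delta\to Q(1)[2]$ vanishes.
\end{proof}

Convolve with $\cS_{\nabla^\vee}$ and apply the pairing. This gives
\[
e\colon\cS_U\longrightarrow\mathbf 1(1)[2],\qquad U=\Delta\otimes\nabla^\vee.
\]
We use two sums of such maps, and keep the notation $(U,e)$ for them. Both are Galois-stable, so we can carry out the construction over $\Div^1$.
\begin{enumerate}
\item[(i)] $\lambda=2\rho^\vee$ with all $\omega$ at once, so that $U=\Delta\otimes\nabla^\vee\otimes X^*(T)$.
\item[(ii)] For $\Lambda=k$: the pairs $(\lambda,\omega)=(\theta^\vee,\theta)$, with $\theta$ the highest root of an absolutely simple factor, together with $\lambda=0$ and all characters of $G_{\ol F}$.
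\end{enumerate}
Hyperbolic localization turns $e$ into a map $e_T\colon U^{\wh T}\to H^2(BT,\Lambda(1))=\hht$. The hyperbolic localization of a convolution is filtered by the weight of the first factor. The first step of this filtration on $(\Delta\otimes\nabla^\vee)^{\wh T}$ is spanned by a tensor of extreme vectors. On it, $e_T$ is the restriction of the Chern class to a fixed point, which is a Weyl conjugate of $\pm\omega$.

The map $e$ induces $T_UA\to A(1)[2]$ over $\Div^1$. Put $\cT_U=R\Gamma(W_F,U)$. Integration over $\Div^1$ gives a natural transformation
\[
\alpha_A\colon\cT_U*A\longrightarrow A.
\]

\subsection{The Leibniz rule}

\begin{thm}\label{thm:leibniz}
There is a map $u\colon U\to\hg$ of representations of $\ld G$, extending $\pm e_T$, such that for all $A,B\in\cC$ we have
\[
\at\circ\,u=\alpha_B-\alpha_A\colon\ \cT_U\otimes\cH(A,B)\longrightarrow\cH(A,B).
\]
Here $\alpha_B$ and $\alpha_A$ act by composition on the left and on the right.
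\end{thm}

\begin{proof}
Let $V$ be a representation of $(\ld G)^I$, and place $U$ at an extra leg $0$. Fusion identifies both $\cS_U*\cS_V$ and $\cS_V*\cS_U$ with $\cS_{U\boxtimes V}$. So $e$ gives two maps
\[
e*1,\ 1*e\colon\ \cS_{U\boxtimes V}\longrightarrow\cS_{1\boxtimes V}(1)[2].
\]
Let $D$ be the locus where the leg $0$ meets another leg, and let $f\colon D\to(\Div^1)^I$ be the projection. Away from $D$ the Hecke stack is a product, and this identifies the two maps naturally in $(I,V)$. Their difference is therefore a map with supports in $D$. By local acyclicity and duality on $\Div^1$, such a map is the same as a map
\[
\gamma_V\colon f_*(\cS_{U\boxtimes V}|_D)\longrightarrow\cS_V.
\]
The source and target of $\gamma_V$ are perverse, so the space of such maps is discrete. The target is locally acyclic, so $\gamma_V$ is determined by its restriction to the locus where the legs in $I$ are distinct.

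For a single leg, $\gamma_V$ is a map of representations $U\otimes V\to V$, natural in $V$. For an external product, it is the sum over $i\in I$ of restriction to the $i$th branch of $D$ followed by the map for the $i$th leg. Indeed, this holds where the legs are distinct. Restriction to the diagonal now gives $\gamma_{V\otimes V'}=\gamma_V\otimes1+1\otimes\gamma_{V'}$. By Tannaka duality, $\gamma_V$ is the action of $U$ on $V$ through an equivariant map $u\colon U\to\hg$.

To compute $u$ on $U^{\wh T}$, pass to a splitting field and apply hyperbolic localization. On the summand $U^{\wh T}\otimes V_\nu$, the two maps are the corresponding maps for the torus $T$. They are the Chern classes of a line bundle at the leg $0$, taken before and after a modification of type $\nu$ at the other leg. So they differ by $\pm\langle e_T,\nu\rangle$ times the class of the diagonal. That class restricts to a generator of $H^2(\Div^1,\Lambda(1))$ on a geometric fiber. Hence $u=\pm e_T$ on $U^{\wh T}$.

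Now integrate over the leg $0$. We find that $\alpha_{T_VA}-T_V\alpha_A$ is the action on $A$ of the composite
\[
\cT_U\otimes V\xrightarrow{\ u\ }R\Gamma(W_F,\hg)\otimes V\longrightarrow\hg^I\otimes V\longrightarrow V,
\]
where the second map is evaluation at the legs and the third is the action. This identification is $W^I$-equivariant and natural in $(I,V)$, because we identified $\gamma_V$ inside an ordinary category. The composite of the last two maps is $\at_V$, since $V$ is pulled back along the evaluation map $X\times BW^I\to B(\ld G)^I$. By \S\ref{ss:action}(2), we obtain
\[
\alpha_{\cF*A}=\cF*\alpha_A+(\at_\cF\circ\,u)*A
\]
naturally in $\cF\in\Perf(X)$, and hence for all colimits of perfect complexes. Take $\cF=\cH(A,B)$, and apply the naturality of $\alpha$ to the evaluation map $\cF*A\to B$.
\end{proof}

\subsection{The Whittaker sheaf}

The next proof follows the treatment of the quasi-minuscule case of the Casselman--Shalika formula by Ng\^o and Polo \cite{NP}.

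\begin{prop}\label{prop:whittaker}
In case \textup{(ii)} of \S\ref{ss:construction}, we have $\alpha_\cW=0$.
\end{prop}

\begin{proof}
The sheaf $\cW$ is the $!$-pushforward of $\psi$ from $\Bun_{U_0}=BU_0(F)$. The line bundles with $\lambda=0$ are trivial there. Let $\lambda=\theta^\vee$ and $V=\Delta=\nabla$. It suffices to show that the map $T_V\cW\to T_V\cW(1)[2]$ of Lemma \ref{lem:chern} is zero.

Stratify the modifications of a $U_0$-bundle by semi-infinite orbits. This filters $T_V\cW$, with one graded piece for each weight $\nu$ of $V$. On a stratum with $\nu\neq0$, the parabolic reduction has constant position relative to the Borel reduction. Our line bundle is then induced from the trivial $T$-bundle, so the map vanishes on that piece. It remains to show that the piece $\nu=0$ vanishes and that at most one other piece is nonzero.

Push forward first to the modified Borel bundle. With a suitable sign for $\nu$, the stalks are $R\Gamma_c(O_\nu,\cS_V\otimes g^*\cL_\psi)$. Here $O_\nu$ is a semi-infinite orbit, $g\colon O_\nu\to B_{\mathrm{dR}}/B_{\mathrm{dR}}^+$ is the sum of the simple root coordinates, and $\cL_\psi$ is the character sheaf defined by $\psi$ and the fundamental exact sequence. Let $\xi$ be a uniformizer of $B_{\mathrm{dR}}^+$. The sheaf $\cL_\psi$ is nontrivial on $\mathbf A^1=\xi^{-1}B_{\mathrm{dR}}^+/B_{\mathrm{dR}}^+$, because the defining $F$-torsor is connected. Hence $R\Gamma_c(\mathbf A^1,\cL_\psi)=0$.

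If $\nu$ is not dominant, a simple root subgroup of $L^+U_0$ preserves $\cS_V$ and acts on $g^*\cL_\psi$ through a nontrivial character sheaf. So the stalks vanish. Only one nonzero weight of $V$ is dominant.

Let $\nu=0$. The support of $\cS_V$ meets $O_0$ in the base point and the sets $L^+U_0\cdot\{u_\beta(t/\xi):t\neq0\}$, with $\beta$ a positive long root of the given factor. The sets of maximal dimension are those with $\beta$ simple, and they index a basis of the zero weight space $V_0$. On these, $g$ is a nonzero multiple of $t$, and its fibers are iterated affine space bundles. On the others $g=0$. So $\cF=g_!(\cS_V|_{O_0})$ restricts to the constant sheaf $V_0[2]$ on $\mathbf G_m$. Moreover $R\Gamma_c(\mathbf A^1,\cF)=V_0$ by geometric Satake, and $H^0_c(\mathbf G_m,\cF)$ maps isomorphically to it. Thus the boundary map identifies the stalk of $\cF$ at $0$ with $H^1_c(\mathbf G_m)\otimes V_0[2]$. This says that $\cF$ is constant on $\mathbf A^1$. Hence $R\Gamma_c(\mathbf A^1,\cF\otimes\cL_\psi)=0$.
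\end{proof}

In case (ii), the image of $u$ contains the center and every simple factor of $\hg$. When $\Lambda=k$ we restrict $e$ along an equivariant section of $u$, so that $U=\hg$. This proves Theorem \ref{thm:intro-leibniz}.

At the point $x$ of \S\ref{ss:completion}, the Atiyah class gives the infinitesimal action of $H$. So $\alpha_A$ gives an $H$-equivariant map $\mu_A\colon\fh\to H^0(x^*\cH(A,A))$ with $\mu_\cW=0$, and
\begin{equation}\label{eq:moment}
Y\cdot f=\mu_B(Y)f-f\mu_A(Y)\qquad\text{for }Y\in\fh,\ f\in H^*(x^*\cH(A,B)).
\end{equation}

\section{Irreducible parameters}\label{s:irreducible}

The irreducible parameters form a smooth open and closed substack of $X$. Over it, $\cC$ is a sum of supercuspidal Bernstein blocks on basic strata \cite[\S X.2]{FS}. In this section we show that $\cA=\cH(\cW,\cW)$ equals $\cO$ there.

\subsection{The rank}

Let $\varphi$ be irreducible with centralizer $S$, and put $\ol S=S/Z(\wh G)^{W_F}$, a finite group. Then $\cA$ is coherent on the component of $\varphi$, and it has locally free cohomology by Lemma \ref{lem:free}. Let $\Xi$ be the lattice in the split center of $G(F)$ defined by a uniformizer. Moving within the component, we assume that the central character attached to $\varphi$ is trivial on $\Xi$. Then $\varphi$ has finite image.

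Let $\rk(\varphi)$ be the Euler characteristic of $x^*\cA$. For a representation $V$ of $\ld G/Z(\wh G)^{W_F}$, let $m_\varphi(V)$ be the Euler characteristic of $(V\otimes x^*\cA)^S$. It is the signed number of generic constituents of $T_V\pi$, summed over the generic $\pi$ with parameter $\varphi$. The function $m_\varphi$ determines $\rk(\varphi)$, because some combination of characters of such $V$ vanishes on $\ol S$ exactly away from $1$.

\begin{lemma}\label{lem:rank}
The complex $x^*\cA$ lies in even degrees. The integers $m_\varphi(V)$ and $\rk(\varphi)$ are independent of $\ell$ once we fix isomorphisms $\ol\Q_\ell\cong\mathbf C$. Let $d(\pi)$ be the formal degree. Then the sum of $d(\pi)\Theta_\pi$ over a Hecke orbit of representations of $G(F)$ with parameter $\varphi$ is stable.
\end{lemma}

\begin{proof}
By \cite[Theorem 6.5.2]{HKW}, for regular elliptic $g$ we have
\[
\Theta_{T_V\pi}(g)=\sum_\nu\dim V_\nu\cdot\Theta_\pi(g_\nu),
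\]
where $\nu$ runs over cocharacters of the centralizer of $g$, and $g_\nu$ is the stable conjugate of $g$ with invariant $\nu$. Supercuspidal characters are linearly independent on the elliptic set, and parameters are independent of $\ell$ \cite[Theorem 1.1]{Sch}. This proves the second assertion.

The constant terms of the local character expansions give $d(T_V\pi)=\dim V\cdot d(\pi)$. We may assume that $V$ is self-dual. Let $M$ be the signed multiplicity matrix of $T_V$, and $M^+$ the unsigned one. Both are symmetric. The matrices $M^+$ come from a module over the representation ring of $\ol S$, so the eigenvalues of $M^+$ are at most $\dim V$. Thus
\[
\dim V\,\langle d,d\r
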